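\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On families of elliptic curves in hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective hyperk\"ahler manifold with $b_2\geq 5$, of any dimension and deformation type, contains a one-parameter family of curves of geometric genus one, sweeping out a surface on which the symplectic form does not vanish. On a very general polarized manifold, the curves whose normalization is isogenous to any given elliptic curve are Zariski dense. The curves are obtained by smoothing isolated cycles of rational curves, which we construct by means of parabolic automorphisms.
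\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Bogomolov and Mumford \cite{MM}, every complex projective $K3$ surface $S$ contains a rational curve and a one-parameter family of (possibly singular) elliptic curves. Flamini, Knutsen and Pacienza \cite{FKP} studied how these curves, and more generally those with hyperelliptic normalizations, produce rational curves in the hyperk\"ahler fourfold $S^{[2]}$. The general projective deformation of $S^{[2]}$, however, is not attached to any surface, and one would like to know what remains of the Bogomolov--Mumford theorem on an arbitrary projective hyperk\"ahler manifold $X$.

If $\dim X=2n$, curves of geometric genus $g$ in $X$ are expected to move in families of dimension
\[
(2n-3)(1-g)+1 .
\]
Thus $g=0$ and $g=1$ are the two genera for which curves are expected in every dimension. For $g=0$ there is a large literature on the known deformation types, see \cite{CMP,MP,BMP}. Much less is known for $g=1$. Hilbert schemes of projective $K3$ surfaces are covered by elliptic curves, but these families have excess dimension, and nothing forces them to deform. Nesterov and Oberdieck \cite{NO} described the elliptic curves of minimal degree in the variety of lines of a general cubic fourfold, and related the count of elliptic curves in other cases to Gromov--Witten invariants, subject to a transversality statement. Voisin \cite{V} asked whether a very general $X$ is covered by elliptic curves; see also \cite{BH}. We know of no earlier existence theorem valid for all polarizations, even for deformations of $S^{[2]}$.

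Let $\sigma$ be the symplectic form of $X$. We call $Z\subset X$ a \emph{symplectic elliptic surface} if it is the image of a morphism $\psi:\Sigma\to X$, where $\Sigma$ is a smooth projective surface with a genus one fibration and $\psi^*\sigma\neq0$. We say that $Z$ is \emph{non-isotrivial} if the fibration can be chosen so. Such a surface is not uniruled, so all but finitely many fibres of $\Sigma$ are mapped onto curves of geometric genus one. Our main result is the following.

\medskip\noindent\textbf{Theorem \ref{thm:all}.}
\emph{Every projective hyperk\"ahler manifold with $b_2\geq5$ contains a symplectic elliptic surface. In particular, it contains a one-parameter family of curves of geometric genus one.}
\medskip

All known hyperk\"ahler manifolds have $b_2\geq 7$. The theorem is deduced by specialization from a stronger statement on the general member of a polarized family.

\medskip\noindent\textbf{Theorem \ref{thm:dense}.}
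\emph{In a locally complete family of polarized hyperk\"ahler manifolds with $b_2\geq5$, the non-isotrivial symplectic elliptic surfaces have Zariski dense union in the very general member. Their union is dense in the classical topology for a residual set of members.}
\medskip

Consequently, on these manifolds the curves with normalization isogenous to any fixed elliptic curve are dense (Corollary \ref{cor:isog}). We do not obtain density on every $X$, and Voisin's question remains open.

As in \cite{MM,FKP}, the plan is to find a reducible curve on a special manifold and to deform it by a dimension count. Our curves are cycles $R_1\cup\dots\cup R_k$, where $R_i$ belongs to the ruling of a uniruled divisor $D_i$. Such a divisor has a $(2n-2)$-dimensional space of rulings. Passing from $D_1$ to $D_2$, and so on back to $D_1$, defines a local self-map of this space, and a cycle is a fixed point of this \emph{return map}. We show that a \emph{nondegenerate} fixed point can be smoothed to an elliptic curve. For a $K3$ surface the space of rulings is a point and there is no condition. In higher dimension the whole difficulty is to find such fixed points.

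We find them on a dense set of manifolds of Picard number three, which have infinitely many Lagrangian fibrations by the recent proof of the SYZ conjecture \cite{EM,OAI}. Large powers of an automorphism translating the fibres shear the uniruled divisors. After an anisotropic rescaling, suitable translates converge to general affine hyperplanes of a symplectic vector space, where the problem becomes one of linear algebra. Finally, we attach rational tails to an \'etale cover of the cycle, to make its class proportional to the polarization.

Several ingredients have antecedents. The dimension estimate is that of Ran \cite{Ran}, used as in \cite{CMP}. Adjusting a class by gluing rigid rational curves goes back to \cite{BHT,LL}. The special manifolds are a variant of those of Amerik and Verbitsky \cite{AV1}, and the dynamics of elliptic fibrations was applied to density problems on $K3$ surfaces by Chen and Lewis \cite{CL}.

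In \S\,\ref{S:poly} we prove the smoothing criterion, and in \S\,\ref{S:lagr} we find a uniruled divisor in any Lagrangian fibration. The special manifolds are studied in \S\,\ref{S:special} and the cycles are constructed in \S\,\ref{S:exist}. The two theorems are proved in \S\,\ref{S:main}.

\medskip
\emph{Conventions.} A hyperk\"ahler manifold is an irreducible holomorphic symplectic one. As the results are classical for $K3$ surfaces, we assume $n\geq2$. We use the Beauville--Bogomolov form $q$ to view curve classes in $\NS(X)_\QQ$. We use freely the Fujiki relations (see \cite{H})
\begin{equation}\label{eq:fujiki}
\int_X\alpha^{2n}=c\,q(\alpha)^n,\qquad \int_Xc_2(X)\,\alpha^{2n-2}=c'q(\alpha)^{n-1},\qquad c,c'>0 .
\end{equation}
If $h$ is an ample class, $\Def(X,h)\subset\Def(X)$ is the smooth hypersurface where $h$ remains of type $(1,1)$. A set is \emph{residual} if it contains a countable intersection of dense open sets, in the classical topology.

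\section{Polygons of rational curves}\label{S:poly}

In this section $X$ is any projective hyperk\"ahler manifold.

\subsection{Rulings of divisors}
On the smooth locus of a prime divisor $D\subset X$, the kernel of $\sigma|_D$ defines a foliation of rank one, the \emph{characteristic foliation}. If $v$ spans it at $x$, then $T_xD=v^\perp$.

Assume that $D$ is uniruled. In the reduced moduli space of maps $\PP^1\to X$ that are birational onto their images, take a component containing a family that dominates $D$. Let $M_D$ be the set of points of this component at which the whole reduced moduli space is smooth. We call the curves parametrized by $M_D$ the \emph{rulings} of $D$, and denote their class by $r_D$. Let $D^\circ$ be the set of smooth points of $D$ lying on a ruling. The next lemma is standard, cf.\ \cite{CMP}.

\begin{lemma}\label{lem:ruling}
The set $D^\circ$ is open and dense in $D$, and is isomorphic to an open subset of the universal curve over $M_D$. The fibres of the resulting smooth map $\pi_D:D^\circ\to M_D$ are leaves of the characteristic foliation. The class $r_D$ is a positive multiple of $[D]$.
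\end{lemma}

\begin{proof}
Let $P\to M_D$ be the universal curve and $u:P\to X$ the evaluation map. Since $X$ is not uniruled, $u$ is a dominant map to $D$. The form $u^*\sigma$ is pulled back from $M_D$, because $\PP^1$ has no holomorphic $1$-forms. Hence the rulings are tangent to the characteristic foliation. There is only one leaf through a smooth point of $D$, so $u$ is injective over $D_{\rm reg}$, and therefore an open immersion there.

Take a resolution $\widetilde D$ of $D$ mapping to a smooth compactification $\overline M$ of $M_D$. Then $\sigma|_{\widetilde D}$ is the pull-back of a generically nondegenerate form $\sigma_M$. For every $(1,1)$-class $\alpha$,
\[
\int_D\alpha\,(\sigma\bar\sigma)^{n-1}=q(\alpha,r_D)\int_{\overline M}(\sigma_M\bar\sigma_M)^{n-1}.
\]
By \eqref{eq:fujiki}, the left side is a positive constant times $q(\alpha,D)$.
\end{proof}

In particular $M_D$ and $D^\circ$ depend only on $D$, so their formation commutes with automorphisms of $X$.

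\subsection{Polygons and tails}
We say that two uniruled prime divisors $D,D'$ \emph{cross} at $x$ if $x\in D^\circ\cap D'^\circ$ and $\sigma(v,v')\neq0$, where $v,v'$ are the characteristic directions at $x$. The last condition means that the ruling of $D$ through $x$ is transverse to $D'$. In this case $D\cap D'$ is smooth at $x$, and both $\pi_D$ and $\pi_{D'}$ are local isomorphisms on it. We obtain a germ of biholomorphism
\begin{equation}\label{eq:transition}
(M_D,\pi_D(x))\longrightarrow(M_{D'},\pi_{D'}(x)).
\end{equation}

A \emph{polygon} consists of uniruled prime divisors $D_i$, rulings $R_i$ of $D_i$ and \emph{vertices} $x_i\in R_i\cap R_{i+1}$, for $i\in\ZZ/k$, such that $D_i$ and $D_{i+1}$ cross at $x_i$ and $x_{i-1}\neq x_i$. The composition of the $k$ maps \eqref{eq:transition} is an automorphism $\rho$ of the germ $(M_{D_1},[R_1])$, called the \emph{return map}. The polygon is \emph{nondegenerate} if $1$ is not an eigenvalue of $d\rho$.

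A \emph{tail} is a ruling of a uniruled prime divisor $D'$ through a point $y\in R_i$ which is not a vertex and at which $D_i$ and $D'$ cross.

\subsection{Smoothing}
A polygon is the image of a cycle of $k$ smooth rational curves. Take the connected \'etale cover of degree $m$ of this cycle, and attach tails to it at finitely many distinct points. (The same tail may be used on several sheets.) The result is a stable map $\varphi:C\to X$ of arithmetic genus one, which we call an \emph{$m$-fold polygon with tails}.

\begin{proposition}\label{prop:smooth}
Let $h$ be an ample class on $X$ and $\varphi:C\to X$ an $m$-fold polygon with tails. Assume that $\varphi_*[C]\in\QQ h$ and that $1$ is not an eigenvalue of $d\rho^m$. Let $\Omega$ be a neighbourhood of $x_1$ in the total space of the Kuranishi family. Then, for all $t\in\Def(X,h)$ close to $0$, the manifold $X_t$ contains a non-isotrivial symplectic elliptic surface meeting $\Omega$.
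\end{proposition}

\begin{proof}
Let $(\M,0)$ be the reduced Kuranishi space of $\varphi$ as a stable map to the fibres of the Kuranishi family. Write $\varphi_\mu:C_\mu\to X_{\pi(\mu)}$ for the map corresponding to $\mu\in\M$. By the usual estimate (tangent space minus obstruction space), every component of $\M$ has dimension at least
\begin{equation}\label{eq:dim}
\chi(\varphi^*T_X)+3p_a(C)-3+\dim\Def(X)=\dim\Def(X,h)+1 .
\end{equation}
On the other hand $\pi(\M)\subset\Def(X,h)$, since $\varphi_*[C]$ is a nonzero multiple of $h$.

\emph{Step 1: the action of a node.} Let $p$ be a node of $C$. Near $p$ the universal curve has equation $xy=a_p(\mu)$. Choose symplectic forms $\sigma_t$, and primitives $\theta_t$ of them in a ball around $\varphi(p)$, holomorphically in $t$. For a small fixed $r>0$, set
\[
I_p(\mu)=\int_{|x|=r}\varphi_\mu^*\theta_{\pi(\mu)} .
\]
Extend $\varphi_\mu$ to a map $\Phi_\mu$ of the $(x,y)$-bidisc, holomorphically in $\mu$, and write $\Phi_\mu^*\sigma_{\pi(\mu)}=\sum c_{ij}(\mu)x^iy^j\,dx\wedge dy$. Up to an exact form, $\Phi_\mu^*\theta_{\pi(\mu)}$ equals $-\sum c_{ij}x^iy^{j+1}dx/(j+1)$. Therefore
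\[
I_p=-2\pi\sqrt{-1}\,\sum_{j\geq0}\frac{c_{jj}}{j+1}\,a_p^{\,j+1}.
\]
The crossing condition says that $c_{00}(0)\neq0$. So $I_p$ is $a_p$ times a unit, and the node $p$ persists on $C_\mu$ if and only if $I_p(\mu)=0$. Using the other branch only changes the sign of $I_p$.

\emph{Step 2: the central fibre.} Let $\mu\in\pi^{-1}(0)$ be close to $0$, and let $R$ be a component of $C$. The circles of Step 1 on the branches of $R$ bound a part of $C_\mu$, which is a sphere with holes. Close up its image in $X$ by discs lying in the chosen balls. This gives a $2$-cycle homologous to $\varphi_*[R]$, over which the integral of $\sigma$ is zero. As $\sigma$ vanishes on holomorphic curves, Stokes' theorem gives
\[
\sum_{p\in R}\pm I_p(\mu)=0 .
\]
A tail has only one node, so this node persists. It then follows that the actions of the nodes of the cycle agree up to sign. Hence either all of these nodes are smoothed, or none is.

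Suppose that none is. Every component of $C_\mu$ is a small deformation of a ruling, hence is a ruling of the same divisor, by the definition of $M_D$. Consecutive rulings in the cycle are related by \eqref{eq:transition}, so the first of them is a fixed point of $\rho^m$. This fixed point is $[R_1]$, because $d\rho^m-1$ is invertible. So the cycle is unchanged. The tails are unchanged as well, since the $R_i$ are transverse to their divisors. Thus $\mu=0$.

\emph{Step 3: the nearby fibres.} Let $I=I_p$, where $p$ is a node of the cycle lying over $x_1$. We take $r$ so small that the circle $|x|=r$ is mapped into $\Omega$. Let $J(\mu)$ be the inverse of the $j$-invariant of $C_\mu$. It is a holomorphic function, vanishing exactly when $C_\mu$ has a non-separating node. By Step 2, both
\[
(\pi,I),\ (\pi,J):\ \M\longrightarrow\Def(X,h)\times\CC
\]
are finite at $0$. By \eqref{eq:dim} they are surjective as maps of germs. So, for $t$ close to $0$, the fibre $\pi^{-1}(t)$ is nonempty and of pure dimension one, and $I$ and $J$ are nonconstant on each of its components.

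Take a small disc $s\mapsto\mu(s)$ in this fibre on which $J\neq0$. Then $C_{\mu(s)}$ is a smooth genus one curve $E_s$, of varying modulus, possibly with rational trees attached. The circle $|x|=r$ is non-separating, so it lies on $E_s$. The disc is contained in a one-dimensional component of the space of stable maps to the projective manifold $X_t$. Hence the maps $E_s\to X_t$ belong to an algebraic one-parameter family $\psi:\Sigma\to X_t$, whose image meets $\Omega$. Finally
\[
\frac{dI}{ds}=\int_{|x|=r}\iota_{\partial/\partial s}\,\psi^*\sigma_t
\]
is not identically zero, so $\psi^*\sigma_t\neq0$.
\end{proof}

\section{Uniruled divisors in Lagrangian fibrations}\label{S:lagr}

Let $f:X\to B$ be a Lagrangian fibration of a projective hyperk\"ahler manifold, and $F$ the pull-back of a very ample class. Recall that $B$ is normal of dimension $n$, that $q(F)=0$, and that the smooth fibres are abelian varieties \cite{Mat}. We call a prime divisor $D$ \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise. For $h$ ample, $D\cdot F^n\cdot h^{n-1}$ is a positive multiple of $q(D,F)$. So $D$ is vertical if and only if $q(D,F)=0$.

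The following statement is close to the results of Hwang and Oguiso \cite{HO} on general singular fibres. We give a direct proof.

\begin{proposition}\label{prop:vertical}
There is a vertical uniruled prime divisor in $X$.
\end{proposition}

\begin{proof}
Assume the contrary. Let $C\subset B$ be the intersection of $n-1$ very general hyperplane sections. Then $Y=f^{-1}(C)$ is smooth and $K_Y$ is pulled back from $C$. The rational curves in a non-uniruled divisor lie in a countable union of proper subvarieties, and $C$ meets the discriminant only at very general points of its divisorial components. So no component of a fibre of $Y\to C$ is uniruled.

Let $\sum m_iG_i$ be a fibre. By adjunction, $m_1K_{G_1}\equiv-\sum_{i\neq1}m_iG_i|_{G_1}$. If the fibre were reducible, or if $G_1$ were singular in codimension one, the canonical class of the normalization of $G_1$ would be negative on general complete intersection curves. Then $G_1$ would be uniruled \cite{MiMo}. So the fibre is $mG$, with $G$ normal.

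Extract an $m$-th root of a local parameter of $C$ and normalize. This gives an \'etale cover of a neighbourhood of $G$, fibred over a disc, with reduced and connected central fibre $G'$. The variety $G'$ is normal and not uniruled, and $K_{G'}$ is trivial. Hence it has canonical, and so rational, singularities \cite{KL}. By semicontinuity $h^1(\mathcal O_{G'})\geq n$, so the Albanese morphism of $G'$ is birational by Kawamata's theorem \cite{Ka}. It contracts no divisor, since $K_{G'}$ is trivial. As its target is smooth, it is an isomorphism.

It follows that, for a suitable finite cover $C'\to C$, the normalization $Y'$ of $Y\times_CC'$ is a smooth family of abelian varieties, and $p:Y'\to X$ is a Lagrangian immersion on every fibre. Then $p^*T_X$ is an extension of $T_{Y'/C'}^\vee$ by $T_{Y'/C'}$. These two bundles are pulled back from the curve $C'$, so $c_2(p^*T_X)=0$ and $c_2(X)\cdot F^{n-1}\cdot h^{n-1}=0$. But by \eqref{eq:fujiki} this number is a positive multiple of $q(F,h)^{n-1}>0$.
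\end{proof}

\section{Special manifolds of Picard number three}\label{S:special}

From now on $b_2\geq5$. We need three results from the literature.

\begin{itemize}
\item[(A)] \cite{AV2}. There is an integer $M>0$, depending only on the deformation class, such that the K\"ahler cone of $X$ is the whole positive cone whenever $\NS(X)$ contains no class $v$ with $-M\leq q(v)<0$. If moreover $X$ is projective, the global Torelli theorem implies that the group $\Gamma$ of automorphisms acting trivially on $\NS(X)^\perp$ has image of finite index in $O(\NS(X))$; see \cite{AV1}.
\item[(B)] \cite[Thm.~1.2]{EM}, \cite{OAI}. A nonzero nef class $F\in\NS(X)$ with $q(F)=0$ has a multiple which is the pull-back of an ample class under a Lagrangian fibration.
\item[(C)] \cite{AV3,AC}. Let $X$ be projective, and let $g$ be an automorphism acting on $H^2$ as a nontrivial unipotent element fixing such a class $F$. Then a power of $g$ preserves every fibre and acts by translations on the smooth ones. Its Betti map (recalled in \S\,\ref{SS:par}) has generic rank $2n$.
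\end{itemize}

We call a projective $X$ \emph{special} if $\NS(X)$ has rank three, contains a nonzero isotropic class, and contains no class $v$ with $-M\leq q(v)<0$.

\subsection{Density}

\begin{lemma}\label{lem:special}
Special manifolds are dense in $\Def(X,h)$.
\end{lemma}

\begin{proof}
Let $\Lambda=H^2(X,\ZZ)$. Choose a prime $\ell\equiv-1$ modulo $8\,M!\,q(h)\,|\det\Lambda|$. By quadratic reciprocity, the numbers $1,\dots,M$, $q(h)$ and $|\det\Lambda|$ are nonzero squares modulo $\ell$, whereas $-1$ is not a square. The nondegenerate space $h^\perp\subset\Lambda\otimes\FF_\ell$ contains a totally isotropic plane $\langle e_1,e_2\rangle$. This is automatic if $b_2\geq6$. If $b_2=5$, then $\det\Lambda>0$, so the space has dimension four and square determinant, hence is split.

Let $P\subset\Lambda_\RR$ be the period plane of a point of $\Def(X,h)$. Since $P^\perp$ has signature $(1,b_2-3)$, it contains vectors $F_0,w_0$ with $q(F_0)=0$ and $h,F_0,w_0$ independent. The quadric $q=0$ has a rational point by Meyer's theorem, hence satisfies weak approximation. So there are primitive $F,w\in\Lambda$, with $q(F)=0$, whose directions are arbitrarily close to those of $F_0,w_0$ and reduce modulo $\ell$ to those of $e_1,e_2$.

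Let $\Lambda_0$ be the saturation of $\langle h,F,w\rangle$. It has signature $(1,2)$, and $\Lambda_0\otimes\FF_\ell=\langle h,e_1,e_2\rangle$. All values of $q$ on $\Lambda_0$ are therefore squares modulo $\ell$, and none lies in $[-M,-1]$. The space $\Lambda_0^\perp\otimes\RR$ contains positive planes close to $P$. By the local Torelli theorem, a very general one is the period of a nearby point of $\Def(X,h)$ with N\'eron--Severi lattice $\Lambda_0$.
\end{proof}

\subsection{Parabolic automorphisms}\label{SS:par}
Let $X$ be special. The rational isotropic rays are dense in the boundary of the ample cone. Each of them, say $\RR_+F$, defines a Lagrangian fibration $f:X\to B$ by (A) and (B). By (A) and (C) there is an element $g\in\Gamma$, unipotent and nontrivial on $\NS(X)$, acting by translations on the smooth fibres $A_b=f^{-1}(b)$. Its action on $\NS(X)$ has the form
\[
r\longmapsto r+q(r,F)w-q(r,w)F-\tfrac12q(w)q(r,F)F,
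\]
with $w\in F^\perp$ and $q(w)<0$. Consequently
\begin{equation}\label{eq:growth}
N^{-2}g_*^Nr\ \text{ tends to a positive multiple of $F$, if } q(r,F)>0 .
\end{equation}
The only classes fixed by $g$ are the multiples of $F$, so $\Gamma$ fixes no nonzero class of $\NS(X)$.

Every effective divisor is positive on the positive cone, hence lies in its closure. So a vertical divisor has class proportional to $F$, and Proposition \ref{prop:vertical} gives a uniruled divisor in each rational isotropic ray. The set $\mathcal D$ of uniruled prime divisors of $X$ is therefore infinite. It is countable, because the space of rational curves has countably many components. Only finitely many members of $\mathcal D$ are vertical for a given $f$, since their rulings lie in singular fibres. A horizontal one cuts an ample divisor on $A_b$, because $D^n\cdot F^n>0$.

Let $x$ be a point of a smooth fibre $A_b$. Choose coordinates $w$ on $B$ centred at $b$, and a local Lagrangian section through $x$. The Hamiltonian flows of the $w_i$ give coordinates $(z,w)$, with $z\in\CC^n$, on the universal cover of a neighbourhood of $A_b$, such that
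\[
x=(0,0),\qquad\sigma=\textstyle\sum dz_i\wedge dw_i,\qquad g(z,w)=(z+\tau(w),w).
\]
The period lattice is $\Pi(w)\ZZ^{2n}$, for a holomorphic matrix $\Pi$. The \emph{Betti map} $\mathfrak b$, with values in $\RR^{2n}$, is defined by $\tau(w)=\Pi(w)\mathfrak b(w)$. Write
\[
\tau(w)-\Pi(w)\mathfrak b(0)=Sw+O(|w|^2).
\]
Then $S=S_b=\Pi(0)\circ d_0\mathfrak b$ is a $\CC$-linear map from $T_bB$ to the Lie algebra of $A_b$, continuous in $b$. The matrix $S$ is symmetric, because $g$ and the deck transformations preserve $\sigma$. For $k\in\ZZ$ and any $\alpha\equiv k\,\mathfrak b(0)$ modulo $\ZZ^{2n}$, we have
\begin{equation}\label{eq:shear}
g^{-k}(z,w)=\bigl(z-\Pi(w)\alpha-kSw+O(|k||w|^2),\,w\bigr).
\end{equation}

\subsection{Conormal directions}
Let $\Xi_b\subset H^0(A_b,\Omega^1)=\CC^n$ be the set of nonzero conormal vectors of the hypersurfaces $D^\circ\cap A_b\subset A_b$ at the points where this intersection is transverse, for all horizontal $D\in\mathcal D$. We call $b$ \emph{good} if:
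\begin{itemize}
\item[(G1)] $S_b$ is invertible and the orbits of $g$ in $A_b$ are dense;
\item[(G2)] for every horizontal $D\in\mathcal D$, the transverse intersection points of $D^\circ$ and $A_b$ are dense in $D\cap A_b$;
\item[(G3)] $\Xi_b$ is Zariski dense in $\CC^n$.
\end{itemize}

\begin{lemma}\label{lem:good}
The good points form a residual subset of $B$.
\end{lemma}

\begin{proof}
By (C), the real analytic map $\mathfrak b$ is a local diffeomorphism on a dense open set. This gives (G1) on a residual set, by Kronecker's theorem. Condition (G2) holds for very general $b$, as $\mathcal D$ is countable.

For (G3), let $W$ be the Zariski closure, in the bundle of lines of $\Omega^1_X$, of the conormal lines of all the $D^\circ$ with $D\in\mathcal D$. It is $\Gamma$-invariant, and it dominates $X$ since $\mathcal D$ is infinite. Suppose that $W$ is not the whole bundle. For $d\gg0$, the forms of degree $d$ vanishing on the generic fibre of $W$ define a nonzero proper saturated subsheaf $\mathcal I\subset\Sym^dT_X$. It is $\Gamma$-invariant, so $c_1(\mathcal I)=0$. But $\Sym^dT_X$ is Hermite--Einstein of degree zero, and the holonomy group $Sp(n)$ acts irreducibly on it. Hence it is slope stable \cite[Ch.~V]{Ko}, a contradiction.

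So the conormal lines are Zariski dense, and they remain so after discarding the finitely many vertical divisors. Restricting them to the fibres of $f$, we see that the union of the $\Xi_b$ is Zariski dense in the vector bundle with fibres $H^0(A_b,\Omega^1)$. Each horizontal $D$ contributes an irreducible constructible subset dominating $B$. For each $d$ we can therefore choose finitely many $D$ such that no nonzero form of degree $d$ vanishes on their conormals over the generic point of $B$. The same then holds over a dense Zariski open set. Intersecting these sets over all $d$ gives (G3).
\end{proof}

\section{Existence of polygons with tails}\label{S:exist}

\subsection{The linear model}
Let $S$ be an invertible symmetric matrix, and give $\CC^{2n}$ the form $\sigma_0=\sum dz_i\wedge dw_i$. For $\xi\in\CC^n$ and $s\in\CC$, the hyperplane $\xi\cdot(z-sSw)=0$ is the orthogonal of the vector $v(\xi,s)=(sS\xi,\xi)$, and
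\[
\sigma_0\bigl(v(\xi,s),v(\xi',s')\bigr)=(s-s')\,\xi\cdot S\xi' .
\]
If $\sigma_0(v,v')\neq0$, then $\langle v,v'\rangle^\perp$ maps isomorphically to both $v^\perp/v$ and $v'^\perp/v'$, and so identifies them. This is the linear version of \eqref{eq:transition}. A cyclic sequence $v_1,\dots,v_k$ with all $\sigma_0(v_i,v_{i+1})\neq0$ thus defines a symplectic automorphism of $v_1^\perp/v_1$, which we call its \emph{holonomy}.

\begin{lemma}\label{lem:linear}
Let $k=6(n-1)$. For $(\xi_i,s_i)_{i\in\ZZ/k}$ in a nonempty Zariski open set, the vectors $v_i=v(\xi_i,s_i)$ satisfy:
\begin{itemize}
\item[(a)] $\sigma_0(v_i,v_{i+1})\neq0$ for all $i$, and $1$ is not an eigenvalue of the holonomy;
\item[(b)] there is a relation $\sum c_iv_i=0$ with all $c_i\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The vectors $v(\xi,s)$ form an irreducible set spanning $\CC^{2n}$. So for a general choice any $2n$ of the $v_i$ form a basis. As $k>2n$, this gives (b). Condition (a) is open, and we only need an example.

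Consider first a sequence $v,a,a'$ of three independent vectors, with holonomy $T$. By construction, $T-1$ takes values in the line $\langle a,a'\rangle\cap v^\perp$. Moreover $T\neq1$, since $T$ moves every vector of $\langle v,a\rangle^\perp$ that is not orthogonal to $a'$. So $T$ is a nontrivial symplectic transvection along that line.

Let $e_1,\dots,e_n$ be an orthonormal basis for $\xi\cdot S\xi'$. Then $\CC^{2n}$ is the orthogonal sum of the symplectic planes $U_j=\langle v(e_j,s):s\in\CC\rangle$. For $v=v(e_1,0)$ we have $v^\perp/v=U_2\oplus\dots\oplus U_n$. For $j\geq2$ and $s\in\{1,2\}$, the triple
\[
v,\quad v(e_1+e_j,s),\quad v(e_1,3)
\]
has as holonomy a nontrivial transvection along $v(e_j,s)\in U_j$. A product of two nontrivial transvections of a plane, along distinct lines, fixes no nonzero vector. So the concatenation of these $2(n-1)$ triples satisfies (a).
\end{proof}

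\subsection{Polygons}
In the rest of this section $X$ is special, and $f$, $g$ are as in \S\,\ref{SS:par}.

\begin{proposition}\label{prop:polygon}
Let $x\in X$ be a point such that $b=f(x)$ is good, and $\Omega$ a neighbourhood of $x$. There is a nondegenerate polygon, formed by horizontal divisors, with all its vertices in $\Omega$.
\end{proposition}

\begin{proof}
We use the coordinates of \S\,\ref{SS:par}. By (G3), we can choose $\xi_i\in\Xi_b$ and $s_i\in\ZZ$ as in Lemma \ref{lem:linear}. By (b) there are points $P_i\in\CC^{2n}$, for $i\in\ZZ/k$, with $P_i-P_{i-1}=c_iv_i$. Both $P_{i-1}$ and $P_i$ lie on an affine hyperplane
\[
H_i=\{\xi_i\cdot(z-s_iSw-\eta_i)=0\},\qquad\eta_i\in\CC^n,
\]
and they are joined by a characteristic line of $H_i$. Following the characteristics from $H_k\cap H_1$ to $H_1\cap H_2$, and so on, defines an affine self-map of $H_k\cap H_1$. By (a), $P_k$ is a nondegenerate fixed point of this map.

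By the definition of $\Xi_b$, there are horizontal $D_i\in\mathcal D$ and points $(z_i,0)$ near which $D_i^\circ$ has an equation
\[
\chi_i(z,w)=\xi_i\cdot(z-z_i)+O(|z-z_i|^2+|w|).
\]
Fix a small $\varepsilon>0$. By (G1), the integers $k$ for which $k\,\mathfrak b(0)$ lies in a given nonempty open subset of $\RR^{2n}/\ZZ^{2n}$ have bounded gaps. So for every $N>0$ there are integers $k_i=s_iN+O_\varepsilon(1)$ and vectors $\alpha_i\equiv k_i\mathfrak b(0)$ such that
\[
|\Pi(0)\alpha_i+z_i-\varepsilon\eta_i|<\varepsilon^2 .
\]
Consider the chart $\Phi(z,w)=(\varepsilon z,\varepsilon w/N)$ on a fixed ball containing all the $P_i$. For $\varepsilon$ small it is an embedding into $\Omega$, and $\Phi^*\sigma$ is a constant multiple of $\sigma_0$. By \eqref{eq:shear}, uniformly on the ball,
\[
\varepsilon^{-1}\chi_i\bigl(g^{-k_i}\Phi(z,w)\bigr)=\xi_i\cdot(z-s_iSw-\eta_i)+O(\varepsilon)+O_\varepsilon(1/N).
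\]
Taking $\varepsilon$ small and then $N$ large, we find in this chart open pieces of the divisors $g^{k_i}(D_i^\circ)$ that are as close as we wish to the $H_i$. Their characteristic foliations, their intersections and the resulting return map are then close to those of the $H_i$, together with their derivatives. A nondegenerate fixed point persists under such a perturbation, and gives the required polygon.
\end{proof}

\subsection{Tails}
The class of this polygon need not be proportional to the polarization, and we now correct it. Let $L_f\subset\NS(X)_\QQ$ be the finitely generated group spanned by the classes $r_D$ of the horizontal $D\in\mathcal D$. It is invariant under $g$.

\begin{lemma}\label{lem:tails}
Let $x\in X$ be a point such that $f(x)$ is good. There is a neighbourhood $\Omega$ of $x$ with the following property. Let $R$ be a germ of smooth curve at a point $y\in\Omega$, not tangent to the fibre of $f$. Then there are horizontal $D'_1,\dots,D'_l\in\mathcal D$, whose classes $r_{D'_i}$ generate $L_f$, and a sequence of integers $N\to\infty$, such that each $g^N(D_i'^\circ)$ meets $R$ transversally at a point tending to $y$.
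\end{lemma}

\begin{proof}
For $y$ in a smooth fibre $A_b$ and $0\neq u\in T_bB$, call a horizontal $D\in\mathcal D$ \emph{visible} from $(y,u)$ if the entire curve $\zeta\mapsto y-\zeta S_bu$ meets $D^\circ$ transversally at some point. This is an open condition on $(y,[u])$.

We claim that, for every $u$, the classes $r_D$ of the divisors visible from $(x,u)$ generate $L_f$. Let $L'$ be the subgroup they generate, and put $b=f(x)$. Fix an integer $e\geq1$ and a horizontal $D\in\mathcal D$. The ample divisor $D\cap A_b$ is not invariant under the flow of the nonzero vector $S_bu$. By (G2), it has a point $x'\in D^\circ$ at which $S_bu$ is transverse to $D$. Some power $g^{e'}$ acts trivially on $L_f/eL_f$, and its orbits in $A_b$ are still dense. Choose a multiple $k$ of $e'$ with $g^{-k}x$ close to $x'$. Then $g^kD$ is visible from $(x,u)$, so $r_D\in L'+eL_f$. Thus the finitely generated group $L_f/L'$ is divisible, hence zero.

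By openness, and by the compactness of the space of directions $[u]$, the claim remains true for all $(y,u)$ with $y$ in a neighbourhood $\Omega$ of $x$.

Now let $\zeta\mapsto c(\zeta)$ parametrize $R$, with $c(0)=y$, and put $u=df(c'(0))$. Take divisors $D'_i$ visible from $(y,u)$ whose classes generate $L_f$. In coordinates centred at $y$, choose $N\to\infty$ such that $N\mathfrak b(0)\to0$ modulo $\ZZ^{2n}$. By \eqref{eq:shear}, the maps $\zeta\mapsto g^{-N}c(\zeta/N)$ converge to $\zeta\mapsto y-\zeta S_{f(y)}u$, uniformly on compact sets. For $N$ large they therefore meet each $D_i'^\circ$ transversally, at a bounded value of $\zeta$.
\end{proof}

\begin{proposition}\label{prop:config}
Let $h$ be an ample class on the special manifold $X$, and $\Omega\subset X$ a nonempty open set. There is an $m$-fold polygon with tails that satisfies the hypotheses of Proposition \ref{prop:smooth} and has its vertices in $\Omega$.
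\end{proposition}

\begin{proof}
Choose nef isotropic classes $F_1,F_2,F_3$ spanning a cone with $h$ in its interior. Let $f_j$ and $g_j$ be the corresponding fibrations and automorphisms. By Lemma \ref{lem:good} there is $x\in\Omega$ such that all three points $f_j(x)$ are good. Shrink $\Omega$ so that the $f_j$ are smooth on it and Lemma \ref{lem:tails} applies to each of them. Proposition \ref{prop:polygon}, applied to $f_1$, gives a nondegenerate polygon with vertices in $\Omega$. Its class $\beta=\sum[R_i]$ lies in $L_{f_1}$.

The tangent directions of $R_1$ and $R_2$ at $x_1$ are not $\sigma$-orthogonal, so they cannot both be tangent to a Lagrangian fibre. For each $j$ we can therefore apply Lemma \ref{lem:tails} to $f_j$ at any point close to $x_1$ on one of these two curves. We do so at four distinct points which are not vertices, twice with $f_1$ and once with each of $f_2,f_3$. Using \eqref{eq:growth}, we obtain:
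\begin{itemize}
\item near the first point, tails whose classes $\delta_1,\dots,\delta_l$ generate $L_{f_1}$;
\item near the other three, tails of classes $\gamma_1,\gamma_2,\gamma_3$, where $\gamma_j$ is as long as we wish and its direction is as close as we wish to that of $F_j$.
\end{itemize}
Fix $c>0$ such that $ch-\beta$ is interior to the cone spanned by the $F_j$. We can then choose the $\gamma_j$ to form a basis of $\NS(X)_\QQ$, with
\[
ch=\beta+\lambda_1\gamma_1+\lambda_2\gamma_2+\lambda_3\gamma_3,\qquad0<\lambda_j<1 .
\]

Let $L=\bigoplus\ZZ\gamma_j$, and choose $e\geq1$ with $eL_{f_1}\subset L$. Choose integers $d_i\geq0$ with $\beta+\sum d_i\delta_i\in eL_{f_1}$. Let $e_0$ be the product of the orders of those eigenvalues of $d\rho$ that are roots of unity. Let $m\equiv1$ modulo $ee_0$ be large. Then $1$ is not an eigenvalue of $d\rho^m$, and $m\beta+\sum d_i\delta_i\in L$. Choose $h_m\in L\cap\QQ h$ at bounded distance from $mch$. Then
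\[
h_m=m\beta+\sum d_i\delta_i+\sum a_j\gamma_j,
\]
with integers $a_j=m\lambda_j+O(1)$. For $m$ large we have $0\leq a_j\leq m$ and $\sum d_i\leq m$. On the $m$-fold cover of the polygon, attach the tail of class $\gamma_j$ on $a_j$ different sheets. Attach $d_i$ copies of the tail of class $\delta_i$ for each $i$, using $\sum d_i$ different sheets in all. The resulting stable map has class $h_m$.
\end{proof}

\section{Elliptic curves on projective hyperk\"ahler manifolds}\label{S:main}

By a \emph{locally complete family} we mean a smooth projective family $p:\X\to T$ of polarized hyperk\"ahler manifolds, over a smooth connected variety, such that the map from $T$ to $\Def(X_t,h)$ is a submersion at every point $t$. Every polarized hyperk\"ahler manifold belongs to such a family: one can take for $T$ an open subset of a Hilbert scheme.

\begin{theorem}\label{thm:dense}
In a locally complete family of polarized hyperk\"ahler manifolds with $b_2\geq5$, the non-isotrivial symplectic elliptic surfaces have Zariski dense union in the very general member. Their union is dense in the classical topology for a residual set of members.
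\end{theorem}

\begin{proof}
Let $\Omega\subset\X$ be open in the classical topology. Let $T_\Omega$ be the interior of the set of those $t$ for which $\Omega\cap X_t$ either is empty or meets a non-isotrivial symplectic elliptic surface of $X_t$. By Propositions \ref{prop:config} and \ref{prop:smooth}, $T_\Omega$ contains every $t\in p(\Omega)$ such that $X_t$ is special. By Lemma \ref{lem:special}, such points are dense in the open set $p(\Omega)$. As $T_\Omega$ also contains the complement of the closure of $p(\Omega)$, it is dense in $T$. Letting $\Omega$ run through a countable basis proves the second assertion.

The family is defined over a countable algebraically closed field $k\subset\CC$. The points of $T$ that are generic over $k$ form the complement of countably many proper subvarieties, so one of them lies in our residual set. The fibres over any two of them are conjugate by an automorphism of $\CC$. The property in the first assertion is invariant under conjugation, so it holds for all of them.
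\end{proof}

\begin{corollary}\label{cor:isog}
Let $X$ be a very general polarized hyperk\"ahler manifold with $b_2\geq5$. For every elliptic curve $E$, the curves in $X$ whose normalization is isogenous to $E$ are Zariski dense. For $X$ in a residual set they are dense in the classical topology.
\end{corollary}

\begin{proof}
The isogeny class of $E$ is dense in the $j$-line. So the fibres isogenous to $E$ are dense in any non-isotrivial genus one fibration.
\end{proof}

An elliptic curve may specialize to a union of rational curves. The nonvanishing of $\sigma$ prevents this from happening to the whole family.

\begin{theorem}\label{thm:all}
Every projective hyperk\"ahler manifold with $b_2\geq5$ contains a symplectic elliptic surface. In particular, it contains a one-parameter family of curves of geometric genus one.
\end{theorem}

\begin{proof}
Realize the manifold as the fibre $X_0$ of a locally complete family, and let $k$ be as above. Pull the family back to a smooth connected curve $T'$ whose image contains $0$ and a point generic over $k$. By Theorem \ref{thm:dense}, the geometric generic fibre over $T'$ contains a symplectic elliptic surface. After a finite base change, its closure is a flat family of surfaces $Z_t\subset X_t$, for $t\in T'$.

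Trivialize $H^2(X_t,\CC)$ near $t=0$, and define an endomorphism $\Psi$ by
\[
q(\Psi\alpha,\alpha')=\int_{Z_t}\alpha\,\alpha' .
\]
It is independent of $t$, and it respects the Hodge decomposition of every $X_t$. Hence $\Psi\sigma_t=\lambda(t)\sigma_t$. The function $\lambda$ is continuous and takes values in the spectrum of $\Psi$, so it is constant. It is nonzero, because $\int_{Z_t}\sigma_t\bar\sigma_t>0$ for general $t$. Therefore $\int_{Z_0}\sigma_0\bar\sigma_0\neq0$, and $\sigma_0$ does not vanish on some component $Z$ of $Z_0$.

The space of stable maps of genus one and fixed degree to the fibres is proper over $T'$. So every point of $Z_0$ lies on the image of a nonconstant stable map of genus one to $Z_0$. Thus $Z$ is covered by curves of geometric genus at most one and of bounded degree. It is not uniruled, as its resolution carries a nonzero holomorphic $2$-form. Hence a general member of a one-parameter covering family of these curves has geometric genus one. A resolution of the total space of this family is the required surface $\Sigma$.
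\end{proof}

Since the transcendental part of $H^2(X,\QQ)$ is an irreducible Hodge structure containing $\sigma$, we obtain:

\begin{corollary}
The transcendental Hodge structure of every projective hyperk\"ahler manifold with $b_2\geq5$ embeds, by pull-back under a morphism, in the second cohomology of a surface with a genus one fibration.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AC} E.~Amerik, S.~Cantat, \emph{Parabolic automorphisms of hyperk\"ahler manifolds: orbits and Betti maps}, preprint (2025).

\bibitem{AV1} E.~Amerik, M.~Verbitsky, \emph{Construction of automorphisms of hyperk\"ahler manifolds}, Compos. Math. \textbf{153} (2017), 1610--1621.

\bibitem{AV2} E.~Amerik, M.~Verbitsky, \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020), 25--38.

\bibitem{AV3} E.~Amerik, M.~Verbitsky, \emph{Parabolic automorphisms of hyperk\"ahler manifolds}, J. Math. Pures Appl. \textbf{179} (2023); arXiv:2112.01951.

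\bibitem{BMP} P.~Beri, G.~Mongardi, G.~Pacienza, \emph{On the Zariski density of rational curves on IHS manifolds}, arXiv:2502.09349.

\bibitem{BHT} F.~Bogomolov, B.~Hassett, Y.~Tschinkel, \emph{Constructing rational curves on $K3$ surfaces}, Duke Math. J. \textbf{157} (2011), 535--550.

\bibitem{BH} A.~Bottini, D.~Huybrechts, \emph{The period-index problem for hyperk\"ahler varieties: lower and upper bounds}, arXiv:2512.15131.

\bibitem{CMP} F.~Charles, G.~Mongardi, G.~Pacienza, \emph{Families of rational curves on holomorphic symplectic varieties and applications to zero-cycles}, Compos. Math. \textbf{160} (2024); arXiv:1907.10970.

\bibitem{CL} X.~Chen, J.~D.~Lewis, \emph{Density of rational curves on $K3$ surfaces}, Math. Ann. \textbf{356} (2013), 331--354.

\bibitem{EM} P.~Engel, M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem{FKP} F.~Flamini, A.~L.~Knutsen, G.~Pacienza, \emph{On families of rational curves in the Hilbert square of a surface} (with an appendix by E.~Sernesi), Michigan Math. J. \textbf{58} (2009), 639--682.

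\bibitem{H} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113.

\bibitem{HO} J.-M.~Hwang, K.~Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. \textbf{131} (2009), 981--1007.

\bibitem{Ka} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compos. Math. \textbf{43} (1981), 253--276.

\bibitem{Ko} S.~Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{KL} J.~Koll\'ar, M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270} (2009), 179--211.

\bibitem{LL} J.~Li, C.~Liedtke, \emph{Rational curves on $K3$ surfaces}, Invent. Math. \textbf{188} (2012), 713--727.

\bibitem{Mat} D.~Matsushita, \emph{On fibre space structures of a projective irreducible symplectic manifold}, Topology \textbf{38} (1999), 79--83; Addendum, \textbf{40} (2001), 431--432.

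\bibitem{MiMo} Y.~Miyaoka, S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem{MP} G.~Mongardi, G.~Pacienza, \emph{Regenerations and applications}, arXiv:2310.18248.

\bibitem{MM} S.~Mori, S.~Mukai, \emph{The uniruledness of the moduli space of curves of genus $11$}, Lecture Notes in Math. \textbf{1016} (1983), 334--353.

\bibitem{NO} D.~Nesterov, G.~Oberdieck, \emph{Elliptic curves in hyper-K\"ahler varieties}, Int. Math. Res. Not. (2021); arXiv:1906.05817.

\bibitem{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint (2026), github.com/openai/math.

\bibitem{Ran} Z.~Ran, \emph{Hodge theory and deformations of maps}, Compos. Math. \textbf{97} (1995), 309--328.

\bibitem{V} C.~Voisin, \emph{On fibrations and measures of irrationality of hyper-K\"ahler manifolds}, Rev. Un. Mat. Argentina \textbf{64} (2022), 165--197.

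\end{thebibliography}

\end{document}
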